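# The Oka principle for holomorphic contact structures on Stein manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Forstnerič proved that a formal complex contact structure on a Stein manifold $X$ is homotopic to a holomorphic one on some Stein subdomain diffeotopic to $X$. We prove the full parametric h-principle, with approximation, on $X$ itself. The main step is a Runge theorem for contact forms on convex sets, which solves a problem of Forstnerič. The same proof gives Runge theorems for locally biholomorphic maps and for holomorphic symplectic forms.

## 1. Introduction

Let $X$ be a complex manifold of dimension $m=2n+1\ge3$, and let $L\to X$ be a holomorphic line bundle. A holomorphic $L$-valued $1$-form $\alpha$ is a *contact form* if $\alpha\wedge(d\alpha)^n$ has no zeros. A *formal contact structure* is a smooth pair $(\alpha,\omega)$, where $\alpha$ is a nowhere vanishing $L$-valued $(1,0)$-form and $\omega$ is a nondegenerate $L$-valued $(2,0)$-form on $\ker\alpha$. With the $C^\infty$ compact-open topologies, there is an inclusion
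$$j:\mathrm{Cont}_{\rm hol}(X,L)\hookrightarrow \mathrm{Cont}_{\rm for}(X,L),\qquad j\alpha=(\alpha,d\alpha|_{\ker\alpha}).$$
A formal structure is *holonomic* on an open set if it equals $j\alpha$ there for a holomorphic contact form $\alpha$.

### Previous results

Let $X$ be Stein. Forstnerič [F20, Theorems 1.2 and 6.1] proved that a formal contact structure, or a compact family of them, can be deformed to be holonomic on a Stein domain $\Omega\subset X$ diffeotopic to $X$. The domain $\Omega$ is a thin neighbourhood of a skeleton, and its size is not controlled. Giraldo and Sánchez-Arellano [GS] extended this to a large class of holomorphic differential relations, again near a skeleton.

To my knowledge, these are the best general results so far. The statement on $X$ itself was known only conditionally [F20, Theorem 1.5], assuming a positive answer to a Runge problem for contact forms [F20, Problem 1.4].

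### New results

Throughout, $P$ is a compact Hausdorff space and $Q\subset P$ is closed.

**Theorem A.** *Let $X$ be a Stein manifold of dimension $2n+1$, $L$ a holomorphic line bundle on $X$, and $K\subset X$ a compact $\mathcal O(X)$-convex set, possibly empty. Let $\theta:P\to\mathrm{Cont}_{\rm for}(X,L)$ be continuous. Assume that $\theta_p$ is holonomic on a fixed neighbourhood of $K$ for all $p\in P$, and on $X$ for all $p\in Q$. Then there is a homotopy $\theta_{p,t}\in\mathrm{Cont}_{\rm for}(X,L)$, $t\in[0,1]$, such that:*

1. *$\theta_{p,t}=\theta_p$ if $t=0$ or $p\in Q$;*
2. *$\theta_{p,1}$ is holonomic on all of $X$ for every $p$;*
3. *$\theta_{p,t}$ is holonomic on a fixed neighbourhood of $K$, and its $1$-form is as close as desired to that of $\theta_p$ on $K$, uniformly in $(p,t)$.*

*In particular, $j$ is a weak homotopy equivalence.*

A *family* on an open set $U$ will mean a continuous map $p\mapsto\alpha_p$ from $P$ to the holomorphic contact forms on $U$. "Near $K$" means on a neighbourhood of $K$ independent of $p$. All approximations and limits of families are uniform in $p$. The next theorem solves [F20, Problem 1.4], including its parametric form.

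**Theorem B.** *Let $K\subset\mathbb C^m$ be compact and convex, and let $\alpha$ be a family near $K$.*

1. *$\alpha$ is a uniform limit on $K$ of families on $\mathbb C^m$.*
2. *Let $K'\supset K$ be compact and convex. Suppose that $(\alpha_p)_{p\in Q}$ extends to a continuous family of contact forms near $K'$. Then $\alpha$ is a uniform limit on $K$ of families $\tau$ near $K'$ with $\tau_p=\alpha_p$ for $p\in Q$.*

**Corollary C.** *Let $X$ be a Stein manifold of dimension $2n+1$.*

1. *Let $\dim X\in\{3,5\}$. Every nowhere vanishing holomorphic section of $K_X\otimes L^{n+1}$ equals $\alpha\wedge(d\alpha)^n$ for some $L$-valued contact form $\alpha$ on $X$. In particular, $X$ carries a holomorphic contact structure if and only if $c_1(TX)$ is divisible by $n+1$ in $H^2(X;\mathbb Z)$.*
2. *If $TX$ is trivial, every holomorphic volume form on $X$ equals $\alpha\wedge(d\alpha)^n$ for some holomorphic $1$-form $\alpha$.*
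3. *If $\dim X=3$, two forms $\alpha_0,\alpha_1$ lie in the same path component of $\mathrm{Cont}_{\rm hol}(X,L)$ if and only if $(\alpha_1\wedge d\alpha_1)/(\alpha_0\wedge d\alpha_0):X\to\mathbb C^*$ is null-homotopic.*

Part 3 answers [F20, Problem 1.8] affirmatively.

**Theorem D.** *Let $m\ge1$ be arbitrary and let $K\subset\mathbb C^m$ be compact and convex. Every locally biholomorphic map from a neighbourhood of $K$ to $\mathbb C^m$ is a uniform limit on $K$ of locally biholomorphic maps $\mathbb C^m\to\mathbb C^m$. If $m$ is even, every holomorphic symplectic form near $K$ is a uniform limit on $K$ of holomorphic symplectic forms on $\mathbb C^m$.*

The first assertion solves [F03, Problem 2]. By the reduction stated in [F03, §1], it follows that every Stein $m$-manifold with trivial tangent bundle immerses holomorphically in $\mathbb C^m$. This is the problem recorded in [Gr, p. 70] and [F03, Problem 1].

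### Method and credit

The key step is a maximum principle, Proposition 4.2: if a contact form can be approximated near each complex hyperplane face of a polydisc, then it can be approximated near the polydisc. We then view a disc as the diagonal of a thin polydisc whose faces lie close to smaller discs. An induction on scales reduces the problem to approximation near a point.

Gluing by compositional splitting is due to Forstnerič [F03, Theorem 4.1], [F20, Lemma 6.3], and we follow his globalisation scheme. The use of primitives $\int e^g$ goes back to Gunning and Narasimhan [GN].

For maps into a complex manifold, a passage from local approximation to polydiscs, and then to convex sets one real face at a time, appears in work of OpenAI [OAI] and of An, Du, Guo, Wang and Xie [ADGWX]. Those arguments also involve thin source coordinates, propagation from boundary discs, and collapsing planar corridors. They impose no differential condition, whereas every change of source here must be locally biholomorphic. We use no result from these two papers.

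## 2. Stability and gluing

We often use the following consequence of the Cauchy estimates: holomorphic $1$-forms that are sufficiently close to a given family on a neighbourhood of a compact set are contact near that set. Convergence on an open set means locally uniform convergence.

**Lemma 2.1 (Gray stability).** *Let $\alpha$ be a family on an open set $W\subset\mathbb C^m$.*

*(a) Suppose that families $\beta^\nu$ converge to $\alpha$ on $W$, and let $W'\Subset W$ be open. For large $\nu$ there are holomorphic maps $\gamma^\nu:W'\to W$ and functions $h^\nu$ with $(\gamma^\nu)^*\beta^\nu=e^{h^\nu}\alpha$. Moreover, $\gamma^\nu\to\mathrm{id}$ and $h^\nu\to0$ uniformly.*

*(b) Suppose that a family $\beta$ satisfies $\beta_p(a)=\alpha_p(a)$ and $d\beta_p(a)=d\alpha_p(a)$ for all $p$. Near $a$ there are biholomorphic maps $\gamma$ fixing $a$ and holomorphic functions $h$ with $\gamma^*\beta=e^h\alpha$.*

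*In both cases $(\gamma,h)$ is continuous in $p$, and equals $(\mathrm{id},0)$ for each $p$ at which the two forms coincide.*

*Proof.* Put $\alpha_t=\alpha+t(\beta-\alpha)$ for $t\in[0,1]$. These forms are contact near $\overline{W'}$ in case (a) for large $\nu$, and near $a$ in case (b). The equations
$$\alpha_t(v_t)=0,\qquad \iota_{v_t}d\alpha_t+\beta-\alpha=f_t\alpha_t$$
determine a holomorphic vector field $v_t$ and a holomorphic function $f_t$. Both are pointwise $O(|\beta-\alpha|)$. Hence the flow $\gamma_t$ of $v_t$ exists up to time $1$ on $W'$, respectively near $a$. Since $\frac d{dt}\gamma_t^*\alpha_t=(f_t\circ\gamma_t)\gamma_t^*\alpha_t$, we may take $\gamma=\gamma_1$ and $h=\int_0^1f_t\circ\gamma_t\,dt$. ∎

In the next lemma, no bound on $\beta^\nu$ is assumed outside the overlap.

**Lemma 2.2 (Gluing).** *Let $U,V$ be open subsets of a Stein manifold $X$, with $V$ contained in a chart over which $L$ is trivial. Let $D\subset U\cup V$ be a Stein compact, and let $A\subset D\cap U$ be compact. Let $\alpha$ be a family on $U$, and let $\beta^\nu$ be families on $V$ converging to $\alpha$ on $U\cap V$.*

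*Then for large $\nu$ there are families $\tau^\nu$ on a fixed neighbourhood of $D$ that converge to $\alpha$ near $A$. If $\beta^\nu_p=\alpha_p$ on $U\cap V$, then $\tau^\nu_p$ agrees with both $\alpha_p$ and $\beta_p^\nu$ on their common domains.*

*Proof.* Choose a smoothly bounded strongly pseudoconvex open set $\Omega$ with $D\subset\Omega\Subset U\cup V$. Choose open sets $U_0\Subset U$ and $V_0\Subset V$ covering $\overline\Omega$, with $A\subset U_0$. Put $U'=U_0\cap\Omega$, $V'=V_0\cap\Omega$ and $W=U'\cap V'$. Let $\chi,1-\chi$ be a smooth partition of unity on $\overline\Omega$ subordinate to $U_0,V_0$.

Let $\mathcal T$ be a linear solution operator for $\bar\partial$ on closed $(0,1)$-forms on $\Omega$, bounded in the sup norms [HL]. Such an operator also exists for $TX$-valued forms, since $TX$ is a direct summand of a trivial bundle. For a bounded holomorphic function or vector field $w$ on $W$, set
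$$\mathcal Aw=(\chi-1)w-\mathcal T(w\bar\partial\chi)\ \text{ on }U',\qquad \mathcal Bw=\chi w-\mathcal T(w\bar\partial\chi)\ \text{ on }V',$$
extending the products by zero. These are bounded linear operators with holomorphic values, and $\mathcal Bw-\mathcal Aw=w$ on $W$.

We omit the index $\nu$. Lemma 2.1 gives $\gamma=\mathrm{id}+c$ and $h$ on a fixed neighbourhood of $\overline W$, with $\gamma^*\beta=e^h\alpha$ and $c,h\to0$.

Embed $X$ in a Euclidean space and take a holomorphic retraction of a neighbourhood onto $X$. Applying it to $x+u$ defines a holomorphic map $\mathsf s(x,u)\in X$ for small $u\in T_xX$. In the chart, $\mathsf s(x,u)=x+u+q(x,u)$ with $q=O(|u|^2)$. Consider the equation
$$w=q(\cdot,\mathcal Aw)+c\big(\mathsf s(\cdot,\mathcal Aw)\big)$$
for a bounded holomorphic vector field $w$ on $W$. For large $\nu$, the right side is a $\frac12$-contraction of a fixed small ball about $0$. Its fixed point is continuous in $p$ and satisfies $\|w\|\le2\|c\|$.

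Put $a=\mathsf s(\cdot,\mathcal Aw)$ on $U'$ and $b=\mathrm{id}+\mathcal Bw$ on $V'$. The equation says that $\gamma\circ a=b$ on $W$. Both maps tend uniformly to the identity. In particular, $a(U')\subset U$ and $b(V')\subset V$ for large $\nu$.

By Cartan's extension theorem on $X\times X$, there are linear maps $I(x,y):L_y\to L_x$, holomorphic in $(x,y)$, with $I(x,x)=\mathrm{id}$. Put $\alpha'=I(\cdot,a)\,a^*\alpha$. In the trivialisation over $W$,
$$b^*\beta=e^g\alpha',\qquad g=h\circ a-\log I(\cdot,a)\to0.$$
Therefore $e^{-\mathcal Ag}\alpha'$ and $e^{-\mathcal Bg}b^*\beta$ agree on $W$, and define a holomorphic form $\tau$ on $\Omega$.

A compact neighbourhood of $D$ in $\Omega$ is the union of a compact subset of $U'$ and a compact subset of $V'$. For large $\nu$, the maps $a$ and $b$ are locally biholomorphic on these sets, and $I(\cdot,a)$ is invertible. Hence $\tau$ is contact there. Also $\tau\to\alpha$ on $U'$. Finally, if $\beta_p=\alpha_p$ on $U\cap V$, then $c_p,h_p,w_p,g_p$ all vanish. ∎

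## 3. Good sets

In Sections 3 and 4 we work with scalar forms on $\mathbb C^m$. Distances are measured in the maximum norm, and $\|\cdot\|_K$ denotes the supremum over $P\times K$.

Fix a closed neighbourhood $Q_1$ of $Q$ and a continuous family $(\sigma_p)_{p\in Q_1}$ of contact forms on $\mathbb C^m$. Call a family $\alpha$ *admissible* if $\alpha_p$ is the restriction of $\sigma_p$ for all $p$ in some neighbourhood of $Q$. If $Q=\varnothing$, we take $Q_1=\varnothing$, and every family is admissible.

**Definition.** Let $\alpha$ be an admissible family on $U\subset\mathbb C^m$. A set is *good* for $\alpha$ if it is contained in a bounded open set $W\subset U$ with the following property: for every ball $B\supset W$, the family $\alpha$ is a uniform limit on $W$ of admissible families on $B$.

The neighbourhood $W$ depends neither on $B$ nor on the accuracy. The notion is invariant under affine changes of coordinates, applied to both $\alpha$ and $\sigma$. In the following statements, $\alpha$ is any admissible family on $U$.

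**Lemma 3.1.** *Let $M$ be a compact metric space and let $Z\subset M\times\mathbb C^m$ be compact. Suppose that all slices $Z_b$, $b\in M$, are good. Then there is $\eta>0$ such that, for every $b\in M$, the $\eta$-neighbourhood of $\bigcup_{d(b',b)\le\eta}Z_{b'}$ is good.*

*Proof.* Otherwise there are counterexamples with $\eta_\nu\to0$ and $b_\nu\to b$. By compactness of $Z$, the corresponding sets eventually lie in any given open set containing $Z_b$. So they are eventually good, a contradiction. ∎

**Lemma 3.2.** *Every point of $U$ is good.*

*Proof.* Let the point be $0$.

*Step 1: an entire model.* For a contact form $\alpha$ near $0$, the kernel of $d\alpha(0)$ is a line complementary to $\ker\alpha(0)$. Let $\pi$ be the projection onto $\ker\alpha(0)$ along this line. For $0<s\le1$, put
$$\delta_s=s\pi+s^2(1-\pi),\qquad \alpha^{[s]}=s^{-2}\delta_s^*\alpha.$$
Write $\alpha(z)(v)=a_0(v)+a_1(z,v)+O(|z|^2|v|)$, with $a_1$ bilinear. As $s\to0$, the forms $\alpha^{[s]}$ converge to
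$$\alpha^{[0]}(z)(v)=a_0(v)+a_1(\pi z,\pi v).$$
This form has constant differential $d\alpha(0)$, and it agrees with $a_0$ on $\ker d\alpha(0)$. It is therefore contact on $\mathbb C^m$. Every $\alpha^{[s]}$ has the same value and exterior derivative at $0$ as $\alpha$.

Choose an open set $N\supset Q$ on which $\alpha_p=\sigma_p$. Choose a continuous $\chi:P\to[0,1]$, supported in $N$ and equal to $1$ near $Q$. Put $\ell_p=\sigma_p^{[\chi(p)]}$ for $p\in N$, and $\ell_p=\alpha_p^{[0]}$ otherwise. Then $\ell$ is an admissible family on $\mathbb C^m$. By Lemma 2.1(b), $\alpha=e^{-h}\gamma^*\ell$ near $0$, where $\gamma(0)=0$ and $(\gamma_p,h_p)=(\mathrm{id},0)$ for $p$ near $Q$.

*Step 2: approximation of $\gamma$.* Write $\gamma=\Lambda\circ\phi$ with $\Lambda=d\gamma(0)$. The maps
$$F_i=(\phi_1,\dots,\phi_i,z_{i+1},\dots,z_m),\qquad 0\le i\le m,$$
are tangent to the identity at $0$. Thus $\phi=\Phi_m\circ\dots\circ\Phi_1$ near $0$, where $\Phi_i=F_i\circ F_{i-1}^{-1}$ changes only the $i$-th coordinate. On a small polydisc independent of $p$, the $i$-th component of $\Phi_i$ has the form
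$$c_i+\int_0^{z_i}e^{g_i}\,dz_i,$$
with $c_i,g_i$ holomorphic, $c_i$ independent of $z_i$, and $g_i(0)=0$.

Replace $c_i,g_i,h$ by their Taylor polynomials of degree $\nu$. This gives entire local biholomorphisms $\Phi_i^\nu$ and polynomials $h^\nu$. The families
$$e^{-h^\nu}(\Lambda\circ\Phi_m^\nu\circ\dots\circ\Phi_1^\nu)^*\ell$$
are admissible on $\mathbb C^m$ and converge to $\alpha$ on a fixed neighbourhood of $0$. ∎

**Lemma 3.3.** *Let $K\subset D\subset\mathbb C^m$ be compact, with $D$ convex. Let $\Psi_s:\mathbb C^m\to\mathbb C^m$, $s\in[0,1]$, be a continuous path of local biholomorphisms with $\Psi_0=\mathrm{id}$ and $\Psi_s(K)\subset U$. Suppose that bounded open sets $V_0,V_1,\dots,V_N$ cover $D$ and satisfy:*

- *$K\subset V_0$ and $\Psi_1(V_0)\subset U$;*
- *$V_1,\dots,V_N$ are pairwise disjoint;*
- *$\Psi_1(V_0\cap V_k)$ is good for every $k\ge1$.*

*Then for every $\varepsilon>0$ there is an admissible family $\tau$ near $D$ with*
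$$\|\tau-\alpha\|_K\le\varepsilon+\max_s\|\Psi_s^*\alpha-\alpha\|_K.$$

*Proof.* For $k\ge1$, choose admissible families $\beta_k^\nu$ on a ball containing $\Psi_1(V_k)$ that converge uniformly to $\alpha$ on $\Psi_1(V_0\cap V_k)$. On the disjoint union $V=V_1\cup\dots\cup V_N$, define $\beta^\nu|_{V_k}=\Psi_1^*\beta^\nu_k$. Then $\beta^\nu\to\Psi_1^*\alpha$ on $V_0\cap V$.

Lemma 2.2 gives a family $\tau$ near $D$ with $\|\tau-\Psi_1^*\alpha\|_K<\varepsilon$. It also gives $\tau_p=\Psi_1^*\sigma_p$ for $p$ in an open neighbourhood $Q'$ of $Q$. We may assume that $\alpha_p=\sigma_p$ for $p\in Q'$.

Choose a continuous $\chi:P\to[0,1]$ equal to $0$ near $Q$ and to $1$ near $P\setminus Q'$. For $p\in Q'$, replace $\tau_p$ by $\Psi_{\chi(p)}^*\sigma_p$. The resulting family is admissible and satisfies the estimate. ∎

## 4. Approximation on convex sets

### 4.1. A planar lemma

Let $G\subset\mathbb C$ be compact and convex, with $0$ in its interior. Put
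$$\mu(\zeta)=\min\{t\ge1:\zeta\in tG\},\qquad \rho(\zeta)=\zeta/\mu(\zeta).$$
Thus $\rho$ is the radial retraction onto $G$.

**Lemma 4.1.** *Let $E\subset\mathbb C$ be compact and $\delta>0$. There are bounded open sets $O\supset G$ and $T_1,\dots,T_N$, points $b_k\in\partial G$, a polynomial $\kappa$, and a continuous path $(\psi_s)_{s\in[0,1]}$ of entire functions without critical points, such that:*

*(a) $E\subset O\cup T_1\cup\dots\cup T_N$, and $G,\overline T_1,\dots,\overline T_N$ are pairwise disjoint closed Jordan domains;*

*(b) $\psi_0=\mathrm{id}$, and $|\psi_s-\mathrm{id}|<\delta$ on $G$ for all $s$;*

*(c) $|\psi_1-\rho|<\delta$ and $|\kappa+\log\mu|<\delta$ on $O$;*

*(d) $|\rho-b_k|<\delta$ on $T_k$.*

*Proof.* Choose $R>1$ with $E\subset\operatorname{int}(RG)$. Choose points $b_1,\dots,b_N$, $N\ge3$, dividing $\partial G$ into open arcs $I_k$ of diameter less than $\delta$, with $b_k$ an endpoint of $I_k$. The compact set
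$$S=G\cup\bigcup_k[b_k,Rb_k]$$
is star-shaped, has connected complement, and has the same interior as $G$.

Choose a continuous real function $g_0$ on $S$ that vanishes on $G$ and satisfies $\int_{[b_k,Rb_k]}e^{g_0}|d\zeta|<\delta/2$ for all $k$. By Mergelyan's theorem, approximate $g_0$ and $-\log\mu$ uniformly on $S$ by polynomials $g$ and $\kappa$. Set
$$\psi_s(\zeta)=\int_0^\zeta e^{sg(\xi)}\,d\xi.$$
Integrate along radial segments. If the approximations are close enough, then (b) holds, and the inequalities in (c) hold on $S$. They therefore hold on a bounded open neighbourhood $O$ of $S$.

Finally, put $T_k=\{tb:1+\eta<t<R,\ b\in I_k'\}$, where $I_k'\Subset I_k$ is an open subarc. Then (d) holds. Condition (a) holds if $\eta>0$ is small enough and the subarcs are large enough. ∎

### 4.2. A maximum principle

A *polydisc* is a product of closed discs of radii $\ge0$ in some affine coordinates. It is *nondegenerate* if all radii are positive. The *faces* of a nondegenerate polydisc $\Delta=\prod D_i$ are the sets $\Delta\cap\{z_i=b\}$ with $b\in\partial D_i$. Each face has complex dimension $m-1$.

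**Proposition 4.2.** *If all faces of a nondegenerate polydisc $\Delta\subset U$ are good, then $\Delta$ is good.*

*Proof.* We may assume that $\Delta$ is the unit polydisc. By Lemma 3.1, there is $\eta\in(0,1)$ such that the $\eta$-neighbourhood of every face is good and the $\eta$-neighbourhood of $\Delta$ lies in $U$. For arbitrary $R>2$, put
$$G=\{|\zeta|\le1+\eta/2\},\quad K=(1+\eta/4)\Delta,\quad D=R\Delta,\quad D^+=(R+1)\Delta.$$
Since $K$ does not depend on $R$, it suffices to approximate $\alpha$ on $K$ by admissible families near $D$. Let $0<\delta<\eta/4$.

*A triangular change of coordinates.* We construct entire functions $u_i,H_i$ of $z_1,\dots,z_i$, starting with $H_0=0$. Given $H_{i-1}$, put
$$u_i=z_ie^{H_{i-1}}.$$
Apply Lemma 4.1 with $E=u_i(D^+)$ to obtain $O^i,T^i_k,b^i_k,\psi^i_s$. Write $T^i=\bigcup_kT^i_k$.

By 4.1(a) and Runge's theorem, a polynomial $h_i$ can approximate $0$ on $G$ and any negative constant on $\overline{T^i}$. Since $H_{i-1}$ is bounded on $D^+$, we can choose $h_i$ so that $|h_i|<\delta$ on $G$, and so that $H_i=H_{i-1}+h_i(u_i)$ satisfies
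$$(R+1)\,|e^{H_i(z)}|\le e^{-m}\qquad\text{whenever }z\in D^+\text{ and }u_i(z)\in T^i.\tag{1}$$
This completes the construction. It has the following property:
$$z\in D^+,\ u_i(z)\in T^i\quad\Longrightarrow\quad u_l(z)\in G\ \text{ for all }l>i.\tag{2}$$
Indeed, suppose inductively that $u_{i+1}(z),\dots,u_{l-1}(z)\in G$. Then $|H_{l-1}(z)-H_i(z)|\le m\delta\le m$, so (1) gives $|u_l(z)|\le1$.

*The cover.* Define
$$V_0=\{z\in\operatorname{int}D^+:u_i(z)\in O^i\text{ for all }i\},\qquad V_{i,k}=\{z\in\operatorname{int}D^+:u_i(z)\in T^i_k\}.$$
These sets cover $D$ by 4.1(a). The sets $V_{i,k}$ are pairwise disjoint by 4.1(a) and (2).

*The maps.* For $s\in[0,1]$, define recursively
$$u_i^s=z_i\exp\Big(s\sum_{l<i}h_l(u_l^s)\Big),\qquad \Psi_s=\big(\psi^1_s(u^s_1),\dots,\psi^m_s(u^s_m)\big).$$
Then $u_i^1=u_i$ and $\Psi_0=\mathrm{id}$. The Jacobian matrix of $\Psi_s$ is triangular with nowhere vanishing diagonal entries. Hence $\Psi_s$ is an entire local biholomorphism.

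By 4.1(c), every point of $\Psi_1(V_0)$ is within $\eta/2+\delta$ of $\Delta$, so $\Psi_1(V_0)\subset U$. On $V_0\cap V_{i,k}$, the $i$-th component of $\Psi_1$ is within $2\delta$ of $b^i_k\in\partial G$, by 4.1(c) and (d). Thus $\Psi_1(V_0\cap V_{i,k})$ lies within $\eta/2+2\delta<\eta$ of a single face of $\Delta$. It is therefore good.

Now take $\delta$ so small that $(1+\eta/3)e^{m\delta}\le1+\eta/2$. For $z\in(1+\eta/3)\Delta$, induction on $i$ gives
$$u_i^s(z)\in G,\qquad |u_i^s(z)-z_i|\le2(e^{m\delta}-1).$$
Consequently $K\subset V_0$ and $\Psi_s(K)\subset U$. By 4.1(b), $\Psi_s\to\mathrm{id}$ uniformly on $(1+\eta/3)\Delta$ as $\delta\to0$, uniformly in $s$. The Cauchy estimates give $\max_s\|\Psi_s^*\alpha-\alpha\|_K\to0$. Lemma 3.3 completes the proof. ∎

### 4.3. Induction on scales

**Proposition 4.3.** *Every polydisc in $U$ is good.*

*Proof.* We use induction on the number $k$ of positive radii. The case $k=0$ is Lemma 3.2. Let $k\ge1$ and $d=m-k$. In coordinates $(x,y,w)\in\mathbb C\times\mathbb C^d\times\mathbb C^{k-1}$, write the polydisc as $D_1\times\{0\}\times\Delta'$, with $\Delta'$ nondegenerate. For a closed disc or point $E\subset D_1$, put
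$$[E]=E\times\{0\}\times\Delta'.$$
By the induction hypothesis, $[E]$ is good when $E$ is a point. By Lemma 3.1, there is $r_0>0$ such that $[E]$ is good for all discs $E\subset D_1$ of radius at most $r_0$. Since $d/(d+1)<1$, finitely many applications of the following claim show that $[D_1]$ is good.

*Claim. Let $E\subset D_1$ be a disc of radius $r>0$. If $[E']$ is good for all discs $E'\subset E$ of radius at most $\frac d{d+1}r$, then $[E]$ is good.*

For $\lambda>0$, introduce linear coordinates $v_0,\dots,v_d$ on $\mathbb C\times\mathbb C^d$ by
$$x=\frac{v_0+\dots+v_d}{d+1},\qquad y_i=\lambda(v_i-v_0)\quad(1\le i\le d).$$
Consider the nondegenerate polydisc
$$\Pi_\lambda=\{v_0,\dots,v_d\in E,\ w\in\Delta'\}.$$
It contains $[E]$ as the subset $v_0=\dots=v_d$. On $\Pi_\lambda$ we have $x\in E$ and $|y|\le2\lambda r$. Hence $\Pi_\lambda\subset U$ for small $\lambda$.

There are two kinds of faces of $\Pi_\lambda$. We measure distances in the fixed coordinates $(x,y,w)$.

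- A face $\{v_i=b\}$, $b\in\partial E$, lies within $2\lambda r$ of $[E_b]$, where $E_b=\frac1{d+1}b+\frac d{d+1}E$. This is a disc in $E$ of radius $\frac d{d+1}r$, so $[E_b]$ is good.
- A face $\{w_i=b\}$ lies within $2\lambda r$ of $[E]\cap\{w_i=b\}$. This polydisc has $k-1$ positive radii, so it is good.

These comparison sets form finitely many compact families, independent of $\lambda$. By Lemma 3.1, all faces of $\Pi_\lambda$ are good for small $\lambda$. Proposition 4.2 shows that $\Pi_\lambda$ is good, and hence so is $[E]$. ∎

### 4.4. Convex sets

**Proposition 4.4.** *Every compact convex subset of $U$ is good.*

*Proof.* We prove the following statement by induction on $k$.

$(C_k)$: For every admissible family and in any affine coordinates, every set $K\times\Delta$ in the domain of the family is good, where $K\subset\mathbb C^k$ is compact convex and $\Delta\subset\mathbb C^{m-k}$ is a polydisc.

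Proposition 4.3 is $(C_0)$, and we need $(C_m)$. Assume $(C_{k-1})$.

After replacing $K\times\Delta$ by a small compact product neighbourhood and translating, we may assume that $K$ is a convex polytope with $0\in\operatorname{int}K$, and that $0\in\Delta$. It now suffices to approximate $\alpha$ uniformly on this enlarged set by admissible families on arbitrarily large balls.

Choose convex compact sets $K_0\supset K_1\supset\dots\supset K_M=K$, where $K_0$ is a polydisc and each $K_i$ is the intersection of $K_{i-1}$ with a real half-space. Proposition 4.3 applies to every admissible family near $K_0\times\Delta$. So it is enough to prove the following for each $i$:

*Every admissible family $\alpha$ on a neighbourhood $U$ of $A=K_i\times\Delta$ is a uniform limit on $A$ of admissible families near $D=K_{i-1}\times\Delta$.*

After a linear change of coordinates in $\mathbb C^k$, we have $A=D\cap\{\operatorname{Re}z_1\le1\}$. Choose a compact convex neighbourhood $G\subset\mathbb C$ of $z_1(A)$ so small that $D_G=D\cap\{z_1\in G\}$ lies in $U$. The slices $D_b=D\cap\{z_1=b\}$, $b\in G$, are good by $(C_{k-1})$. Let $\eta$ be given by Lemma 3.1 for these slices. In particular, the $\eta$-neighbourhood of $D_G$ lies in $U$.

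Since $D$ is convex and contains $0$, the continuous map $\varrho(z)=z/\mu(z_1)$ sends $D$ into $D_G$. Its first component is $\rho(z_1)$.

Apply Lemma 4.1 with $E=z_1(D)$ and $\delta\in(0,1)$. Write $z=(z_1,z')\in\mathbb C\times\mathbb C^{m-1}$, and let $D^\delta$ be the open $\delta$-neighbourhood of $D$. Define
$$\Psi_s(z)=\big(\psi_s(z_1),e^{s\kappa(z_1)}z'\big),$$
$$V_0=\{z\in D^\delta:z_1\in O\},\qquad V_l=\{z\in D^\delta:z_1\in T_l\}\quad(l\ge1).$$
The maps $\Psi_s$ are entire local biholomorphisms. These open sets cover $D$, those with $l\ge1$ are pairwise disjoint, and $A\subset V_0$.

By 4.1(c), $|\Psi_1-\varrho|\le C\delta$ on $V_0$, with $C$ depending only on $D$. For $z\in V_0$, choose $z^*\in D$ with $|z-z^*|<\delta$. If $\delta$ is small, uniform continuity of $\varrho$ on bounded sets gives $|\Psi_1(z)-\varrho(z^*)|<\eta$. If also $z\in V_l$, then 4.1(d) gives $|\rho(z_1^*)-b_l|<\eta$. Hence $\Psi_1(V_0)\subset U$, and each $\Psi_1(V_0\cap V_l)$ is good.

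Finally, $|\psi_s-\mathrm{id}|<\delta$ and $|\kappa|<\delta$ on $G$. So $\Psi_s\to\mathrm{id}$ on a fixed neighbourhood of $A$ as $\delta\to0$, uniformly in $s$. Lemma 3.3 gives the required approximation. ∎

### 4.5. Proof of Theorem B

(1) Take $Q=\varnothing$. Exhaust $\mathbb C^m$ by closed balls $B_1\Subset B_2\Subset\cdots$ containing $K$. By Proposition 4.4, approximate $\alpha$ on $K$ by a family $\tau^1$ near $B_1$. Then successively approximate $\tau^i$ on $B_i$ by a family $\tau^{i+1}$ near $B_{i+1}$. Once $\tau^i$ is chosen, require the sum of all later errors to be so small that the limit is contact on $B_{i-1}$. The limit is the required family.

(2) Choose a bounded convex open set $V\supset K'$ such that $(\alpha_p)_{p\in Q}$ is defined near $\overline V$. By the Banach-space-valued Tietze theorem, it extends to a continuous map $p\mapsto\hat\alpha_p$ from $P$ to the bounded holomorphic $1$-forms on $V$. Choose compact convex neighbourhoods $K_+$ of $K$ and $K'_+$ of $K'$, with $K_+\subset K_+'\subset V$ and $\alpha$ defined near $K_+$.

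Let $\delta>0$ be small. For $p$ in a closed neighbourhood $Q_1$ of $Q$, the form $\hat\alpha_p$ is contact near $K'_+$ and is $\delta$-close to $\alpha_p$ on $K_+$. By (1), there is a family $(\sigma_p)_{p\in Q_1}$ on $\mathbb C^m$ that is $\delta$-close to $\hat\alpha$ on $K'_+$. Choose it so close that all convex combinations of $\sigma_p$ and $\hat\alpha_p$ are contact near $K'$.

Let $\chi:P\to[0,1]$ be continuous, equal to $1$ near $Q$, and supported in $\operatorname{int}Q_1$. Then $\alpha+\chi(\sigma-\alpha)$ is $2\delta$-close to $\alpha$ on $K_+$. It is therefore a family near $K$, and it is admissible for $\sigma$. By Proposition 4.4, it is $\delta$-close on $K$ to an admissible family $\tau'$ near $K'$.

Choose a continuous $\chi':P\to[0,1]$, equal to $1$ on $Q$ and supported in an open set on which $\tau'_p=\sigma_p$. Then $\tau=\tau'+\chi'(\hat\alpha-\sigma)$ is a family near $K'$. It equals $\alpha$ for $p\in Q$, and $\|\tau-\alpha\|_K\le4\delta$. ∎

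## 5. Proof of Theorem A

A *formal family* is a continuous map $P\to\mathrm{Cont}_{\rm for}(X,L)$ that is holonomic on $X$ for $p\in Q$. For compact sets $A\subset A'$, write $A\rightsquigarrow A'$ if the following holds:

> Every formal family that is holonomic near $A$ is homotopic, relative to $Q$, to one that is holonomic near $A'$. The homotopy can be chosen holonomic on a fixed neighbourhood of $A$, with $1$-forms as close as desired on $A$ to the initial ones.

We use two published results.

**Handle lemma** ([F20, Lemma 5.1 and its proof]). *Suppose that $A$ and $A'=A\cup M$ are Stein compacts, where $M=\overline{A'\setminus A}$ is an embedded totally real $C^2$ submanifold, possibly with boundary. Then $A\rightsquigarrow A'$.*

We say that a Stein compact $A\cup B$ is obtained from a compact set $A$ by a *convex bump* if $B$ and $A\cap B$ are compact and convex in a holomorphic chart around $B$. The second result is the standard description of a Stein manifold by bumps and handles.

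**Exhaustion lemma** ([F03, §6]; see also [F17, §§5.10–5.11]). *Let $U$ be a neighbourhood of a compact $\mathcal O(X)$-convex set $K$ in a Stein manifold $X$. There is an exhaustion of $X$ by compact strongly pseudoconvex domains $X_i\subset\operatorname{int}X_{i+1}$, with $K\subset\operatorname{int}X_0$ and $X_0\subset U$, such that each step is of one of two types.*

- *Noncritical: $X_{i+1}$ is obtained from $X_i$ by finitely many convex bumps.*
- *Critical: finitely many convex bumps lead from $X_i$ to a strongly pseudoconvex domain $Y$, to which a smooth totally real disc $M$, possibly a point, is attached. The union $Y\cup M$ is a Stein compact. Each of its neighbourhoods contains a compact set $Y'\supset X_i$ from which finitely many convex bumps lead to a set containing $X_{i+1}$.*

Theorem B supplies the remaining step.

**Lemma 5.1.** *If $A\cup B$ is obtained from $A$ by a convex bump, then $A\rightsquigarrow A\cup B$.*

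*Proof.* Put $C=A\cap B$. We may assume that $C\ne\varnothing$, since otherwise we can first add a point of $B$ to $A$ by the handle lemma. Trivialise $L$ on a convex neighbourhood of $B$ in the chart. Let $\theta$ be a formal family with $\theta=j\alpha$ near $A$.

*The holomorphic extension.* Choose a compact convex neighbourhood $C_+$ of $C$ in the domain of $\alpha$. Then choose an open neighbourhood $U$ of $A$ in that domain, and a compact convex neighbourhood $B_1$ of $B$, so small that $U\cap B_1\subset C_+$.

Apply Theorem B(2) to the pair $C_+\cap B_1\subset B_1$. This gives families $\beta^\nu$ on $V=\operatorname{int}B_1$ that converge to $\alpha$ on $U\cap V$ and equal $\alpha$ for $p\in Q$. Lemma 2.2 gives families $\tau^\nu$ on a fixed neighbourhood of $A\cup B$ that converge to $\alpha$ near $A$ and equal $\alpha$ for $p\in Q$.

*The homotopy.* In the same way, choose a compact neighbourhood $A_2$ of $A$, a compact convex neighbourhood $B_2$ of $B$, and a compact convex set $C_2$ with $A_2\cap B_2\subset C_2\subset B_2$. Take them so small that all $\tau^\nu$ are defined near $A_2\cup B_2$ and converge to $\alpha$ near $A_2\cup C_2$. Fix $\tau=\tau^\nu$ with $\nu$ large. Then
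$$j\big((1-t)\alpha+t\tau\big),\qquad t\in[0,1],\tag{3}$$
is an arbitrarily small holonomic homotopy near $A_2\cup C_2$. We extend it formally over $B_2$.

Over $B_2$, formal structures are maps into a fixed manifold $F$. The set
$$Z=(B_2\times\{0,1\})\cup(C_2\times[0,1])$$
is an absolute retract, since it is built by successively joining compact convex sets along nonempty convex sets. Let $r_1:B_2\times[0,1]\to Z$ be a retraction, and put $r_s=(1-s)\,\mathrm{id}+sr_1$.

Define a continuous map
$$f:(P\times Z)\cup(Q\times B_2\times[0,1])\to F$$
by $\theta$ at $t=0$, by $j\tau$ at $t=1$, by (3) over $C_2$, and by the constant homotopy for $p\in Q$. Since $F$ is a manifold, $f$ extends to a neighbourhood of its domain. This neighbourhood contains $Q'\times B_2\times[0,1]$ for some open $Q'\supset Q$. Choose a continuous $\chi:P\to[0,1]$ equal to $0$ on $Q$ and to $1$ off $Q'$. Then
$$(p,z,t)\mapsto f\big(p,r_{\chi(p)}(z,t)\big)$$
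is the required extension.

We now have a homotopy from $\theta$ to $j\tau$ over $A_2\cup B_2$. Smooth it in the space variable, leaving it unchanged near $A$, for $t\in\{0,1\}$, and for $p\in Q$. Finally, replace $t$ by $t\chi_1(x)$, where $\chi_1$ is a smooth cutoff equal to $1$ near $A\cup B$ and supported in the interior of $A_2\cup B_2$. This extends the homotopy to $X$. ∎

*Proof of Theorem A.* Choose the exhaustion so that $\theta$ is holonomic near $X_0$. In a noncritical step, Lemma 5.1 gives $X_i\rightsquigarrow X_{i+1}$.

In a critical step, Lemma 5.1 and the handle lemma make the family holonomic on a neighbourhood of $Y\cup M$. Choose $Y'$ in that neighbourhood and apply Lemma 5.1 again. All sets on which we approximate contain $X_i$. Thus $X_i\rightsquigarrow X_{i+1}$ in this case too.

Perform these homotopies successively on the time intervals $[1-2^{-i},1-2^{-i-1}]$, with error at most $\varepsilon_i$ on $X_i$. Let $\alpha^i$ be the holomorphic family near $X_i$ at the start of step $i$. Choose the errors inductively so that their total is as small as desired, and so that every holomorphic form within $\sum_{l\ge i}\varepsilon_l$ of $\alpha_p^i$ on $\operatorname{int}X_i$ is contact on $X_{i-1}$.

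As $t\to1$, the forms converge locally uniformly, and hence with all derivatives, to a family of holomorphic contact forms on $X$. So the homotopy extends continuously to $t=1$ and satisfies (1)–(3).

Taking $K=\varnothing$, $P$ a closed ball of any dimension, and $Q=\partial P$ shows that $j$ is a weak homotopy equivalence. ∎

## 6. Proofs of Corollary C and Theorem D

*Proof of Corollary C.* Let $\Theta$ be a nowhere vanishing holomorphic section of $K_X\otimes L^{n+1}$. Suppose that some formal structure satisfies $\alpha\wedge\omega^n=\Theta$. Theorem A gives a contact form $\alpha_1$ for which $\Theta/(\alpha_1\wedge(d\alpha_1)^n)$ is null-homotopic. This quotient equals $e^g$ with $g$ holomorphic, and $e^{g/(n+1)}\alpha_1$ has volume form $\Theta$. For (1) and (2), it therefore suffices to find such a formal structure.

(1) The manifold $X$ has the homotopy type of a CW complex of dimension at most $2n+1$. Hence $T^*X\otimes L$ has a nowhere vanishing smooth section $\alpha$. The forms $\omega$ on $\ker\alpha$ with $\alpha\wedge\omega^n=\Theta$ are the sections of a fibre bundle. For $n=1$, its fibre is a point. For $n=2$, its fibre is the affine quadric $\{\mathrm{Pf}=1\}\subset\Lambda^2\mathbb C^4\cong\mathbb C^6$. This quadric is homotopy equivalent to $S^5$, and so is $4$-connected. In both cases a section exists.

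Since $\mathrm{Pic}(X)\cong H^2(X;\mathbb Z)$, a line bundle $L$ with $K_X\otimes L^{n+1}$ trivial exists exactly when $n+1$ divides $c_1(TX)$. Conversely, every $L$-valued contact form trivialises $K_X\otimes L^{n+1}$.

(2) Choose a coframe $e_0,\dots,e_{2n}$. Take $\omega=\sum_{i=1}^n e_{2i-1}\wedge e_{2i}$ and $\alpha=fe_0$, with $f$ determined by $\alpha\wedge\omega^n=\Theta$.

(3) By [F20, Proposition 1.6], when $\dim X=3$ the path components of $\mathrm{Cont}_{\rm for}(X,L)$ are classified by the homotopy class of the trivialisation $\alpha\wedge\omega$. Apply Theorem A. ∎

*Proof of Theorem D.* A symplectic form near a convex compact set is exact. We therefore consider two classes of objects:

- locally biholomorphic maps $f$ into $\mathbb C^m$;
- holomorphic $1$-forms $\lambda$ with $d\lambda$ nondegenerate.

Both are defined by open conditions on $1$-jets and are preserved by locally biholomorphic pullback. Apart from these two properties, the proof of Theorem B uses the contact condition only in Lemmas 2.1, 2.2 (with $X=\mathbb C^m$) and 3.2. In these lemmas, replace the action $h\cdot\alpha=e^h\alpha$ of holomorphic functions by
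$$h\cdot f=f,\qquad h\cdot\lambda=\lambda+dh.$$
Both actions are additive in $h$ and compatible with pullback.

*Lemma 2.1.* For maps, the inverse function theorem solves $\tilde f\circ\gamma=f$, and we take $h=0$. For forms, put $\lambda_t=\lambda+t(\tilde\lambda-\lambda)$ and solve Moser's equation $\iota_{v_t}d\lambda_t=\lambda-\tilde\lambda$. The flow satisfies $\gamma_1^*\tilde\lambda=\lambda+dh$, where $h=\int_0^1\lambda_t(v_t)\circ\gamma_t\,dt$. Parts (a) and (b) follow as before.

*Lemma 2.2.* Construct $a$ and $b$ exactly as before, and put $g=h\circ a$. Then $b^*\beta=g\cdot a^*\alpha$ on the overlap. Hence $(-\mathcal Ag)\cdot a^*\alpha$ and $(-\mathcal Bg)\cdot b^*\beta$ agree there and define the glued object.

*Lemma 3.2.* In Step 1, use
$$f^{[s]}(z)=f(0)+\frac{f(sz)-f(0)}s,$$
and the same formula for the coefficient vector of $\lambda$. Then $df^{[s]}(z)=df(sz)$ and $d\lambda^{[s]}(z)=d\lambda(sz)$. These deformations stay in the respective classes, preserve the $1$-jet at $0$, and are entire at $s=0$. Step 2 is unchanged, with the new action in place of multiplication by $e^{-h}$.

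Thus Theorem B holds for both classes. For symplectic forms, approximate a primitive on a convex neighbourhood of $K$ and differentiate. ∎
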